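# The computational threshold for sparse regression under a sparse eigenvalue condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $s$-sparse linear regression with normalized columns and smallest $ts$-sparse eigenvalue at least $\lambda$, where $t\ge2$. Exhaustive search attains the minimax rate for every $\lambda>0$. We prove that, under the randomized Exponential Time Hypothesis, the threshold for polynomial-time estimation is exactly $\lambda=1/t$. Below it, no polynomial-time estimator improves by a constant factor on the zero estimator, even without noise. The same construction shows that sparse recovery is hard under the restricted isometry condition $\delta_{2s}\le0.745$, whereas $\ell_1$ minimization is known to succeed when $\delta_{2s}<0.707$. More generally, $\ell_1$ minimization tolerates the largest restricted condition number that any polynomial-time method can tolerate, up to an additive $1$.

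## 1. Introduction

We observe
$$Y=X\beta+\sigma\xi ,$$
where $X\in\mathbb R^{n\times p}$, the vector $\beta$ has at most $s$ nonzero entries, and $\xi$ is a $1$-sub-Gaussian vector. Put $A=X/\sqrt n$.

Let $\lambda_r(A)$ and $L_r(A)$ be the minimum and maximum of $\|Av\|^2$ over unit vectors with at most $\lceil r\rceil$ nonzero entries. The restricted condition number is $\kappa_r=L_r/\lambda_r$. The restricted isometry constant is $\delta_r=\max(1-\lambda_r,L_r-1)$. We call $A$ *normalized* if its columns have norm at most $1$.

Statistically, little is needed. If the $2s$-sparse eigenvalues are bounded away from $0$, exhaustive search has squared error $O(\sigma^2s\log(ep/s)/n)$, the minimax order [17]. Known efficient methods need more. For example, the adaptive thresholding procedure of Ndaoud [15] attains this rate, and the oracle rate $\sigma^2s/n$ for well separated signals, when $\kappa_{3s}$ is close to $1$. That paper asks whether the oracle rate is attainable in polynomial time under mild assumptions on the design, and leaves open the dependence on the condition number. We determine how much must be assumed.

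### Previous results

*Algorithms.* Cai and Zhang [3] proved that $\ell_1$ minimization recovers every $s$-sparse vector if $\delta_{ts}<\sqrt{1-1/t}$, for $t\ge4/3$. After rescaling, this condition reads
$$\kappa_{ts}<\kappa^*(t):=2t-1+2\sqrt{t(t-1)} .$$
It is sharp for $\ell_1$ minimization [3,5], but the counterexamples do not constrain other algorithms. Lower sparse eigenvalues and column norms alone also give guarantees, through Maurey's sampling argument [11,16].

*Lower bounds.* Finding sparse solutions is NP-hard for unrestricted matrices [13]. For estimators with sparse output, the prediction error must deteriorate with the restricted eigenvalue constant [21]; see [8] for a connection to lattice problems. A conjecture on sparse PCA implies that prediction needs about $s^2$ samples for some ill-conditioned Gaussian designs [2,10].

The closest result is by Lin, Mirrokni and Woodruff [12]. Under the Small-Set Expansion Hypothesis they prove a conjecture of Axiotis and Sviridenko [1]: the best $s$-sparse fit to an arbitrary response cannot be matched efficiently with $O(s\kappa^{1-\gamma})$ variables, for any $\gamma>0$.

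To my knowledge, no earlier result derives hardness of recovering $\beta$ from a worst-case assumption when $\lambda_{2s}$ or $1-\delta_{2s}$ is promised to be at least a positive constant.

### New results

The randomized Exponential Time Hypothesis (rETH) states that, for some $c>0$, no randomized algorithm decides 3-SAT on $\nu$ variables in time $O(2^{c\nu})$.

Call a class of pairs $(A,s)$ **hard** if there is no $\eta>0$ and no randomized polynomial-time algorithm with the following guarantee. For every rational $(A,s)$ in the class and every $\beta\in\{0,1\}^p$ with $s$ ones, on input $(A,s,A\beta)$ it returns, with probability at least $\eta$, a vector satisfying
$$\|\hat\beta-\beta\|^2\le(1-\eta^2)\|\beta\|^2. \tag{1}$$
The output need not be sparse.

**Theorem 1 (exact threshold).** Fix $t\ge2$ and $\lambda\in(0,1)$. Consider normalized designs with $\lambda_{ts}(A)\ge\lambda$.

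**(a)** If $\lambda<1/t$, this class is hard under rETH.

**(b)** If $\lambda>1/t$, there are $C=C(t,\lambda)$ and a polynomial-time estimator, which uses $\sigma>0$ but not $s$, such that with probability at least $1-2/p$,
$$\|\hat\beta-\beta\|^2\le C\sigma^2s\log p/n .$$
On the same event, if all nonzero $|\beta_j|$ exceed $C\sigma\sqrt{\log p/n}$, then $\hat\beta$ equals the least squares estimator on the true support.

Part (a) is the main contribution. Part (b) uses known methods [11,16,20], with the constant tracked exactly.

**Theorem 2 (restricted isometries).** Assume rETH. For $t\ge2$ and $\kappa>\kappa^*(t)+1$, the class $\kappa_{ts}(A)\le\kappa$ is hard. In particular, the class $\delta_{2s}(A)\le\delta$ is hard for every $\delta>(7+4\sqrt2)/17=0.7445\ldots$

| Promise | Exhaustive search succeeds | Polynomial time succeeds | Hard under rETH |
|---|---|---|---|
| normalized, $\lambda_{ts}\ge\lambda$ | $\lambda>0$ | $\lambda>1/t$ | $\lambda<1/t$ |
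| $\kappa_{ts}\le\kappa$ | $\kappa<\infty$ | $\kappa<\kappa^*(t)$ [3] | $\kappa>\kappa^*(t)+1$ |
| $\delta_{2s}\le\delta$ | $\delta<1$ | $\delta<0.7071\ldots$ [3] | $\delta>0.7445\ldots$ |

The lower bounds extend to noisy data, since a reduction can add Gaussian noise itself. They also hold for Gaussian designs with known covariance and any polynomial sample size. Indeed, if $\Xi$ is a standard Gaussian matrix, then $X=\Xi A$ has independent $N(0,A^\top A)$ rows, and $X\beta$ is computable from $A\beta$.

**Theorem 3.** Assume rETH.

**(a)** For any fixed $t\ge2$ and $\varepsilon\in(0,1)$, no randomized polynomial-time algorithm distinguishes $\delta_{ts}(A)\le\varepsilon$ from $\lambda_s(A)=0$.

**(b)** For any fixed $C\ge0$, no randomized polynomial-time algorithm, given $s$, $y$ and a matrix $A$ of full column rank, returns with probability $2/3$ a vector $v$ with
$$\|Av-y\|^2\le\min_{\|z\|_0\le s}\|Az-y\|^2+1,\qquad \|v\|_0\le\Big(C+\frac{\kappa_{\|v\|_0+s}(A)}{20}\Big)s .$$

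Gaps like that in (a) were previously obtained from Small-Set Expansion [14]. Part (b) proves the Axiotis–Sviridenko conjecture from rETH. It replaces the factor $\kappa^{1-\gamma}$ in the theorem of [12] by $\kappa/20$, which matches the $O(s\kappa)$ algorithm of [1] up to a constant.

### Outline

Our matrix is built from spikes and Walsh functions. Indicators of subspaces give sparse linear relations between these two bases, as in the uncertainty principle of Donoho and Stark [6].

Section 3 shows that, after averaging over a scaling group, every sparse approximate relation comes from a subspace of a special form. Sections 4 and 5 delete spikes so that just one such subspace survives. It encodes the solution of a 3-SAT instance. Section 6 computes the sparse eigenvalues and proves the lower bounds, and Section 7 proves Theorem 1(b).

## 2. Two cited results

**Fact A** [4,9]. Under rETH there are $\Delta$ and $c>0$ such that no randomized algorithm running in time $O(2^{c\nu})$ distinguishes unsatisfiable from uniquely satisfiable 3-CNFs with $\nu$ variables, each occurring in at most $\Delta$ clauses.

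Without the bound on occurrences, this is the isolation theorem of [4]. The sparsification lemma [9] supplies that bound. It writes a formula as a disjunction of sparse formulas, and so preserves the property of having at most one solution.

For a finite subset $T$ of an $\mathbb F_2$-vector space, let $E(T)$ count the quadruples in $T^4$ with sum zero.

**Fact B** (Balog–Szemerédi–Gowers and Ruzsa [7,18]; see [19]). For each $c>0$ there is $c'>0$ such that, if $E(T)\ge c|T|^3$, then some $\mathbb F_2$-subspace $H$ satisfies $|H|\le|T|/c'$ and $|T\cap H|\ge c'|T|$.

Throughout, $\mathbb F$ is the field with $q$ elements, where $q$ is a large constant power of $2$.

## 3. A robust uncertainty principle

Let $V=E_1\oplus\dots\oplus E_J$ be an $\mathbb F$-vector space of even dimension $M$, with coordinates chosen in each summand. Put $R=q^{M/2}$. The Fourier transform
$$\mathcal Ff(\xi)=\frac1R\sum_{x\in V}(-1)^{\operatorname{Tr}(x\cdot\xi)}f(x)$$
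is an orthogonal map of $\mathbb R^V$.

The group $\Gamma=(\mathbb F^\times)^J$ acts on $V$ by scaling each summand separately. Let $\Pi$ be the orthogonal projection of $\mathbb R^V$ that averages over $\Gamma$-orbits. Call $W\subseteq V$ **split** if $W=\bigoplus_iW_i$ for $\mathbb F$-subspaces $W_i\subseteq E_i$. If $W$ is split and $|W|=R$, then
$$\Pi\mathbf 1_W=\mathbf 1_W,\qquad \mathcal F\mathbf 1_W=\mathbf 1_{W^\perp}. \tag{2}$$

**Lemma 4.** For all $C,\varepsilon>0$ there are $c,q_0>0$ such that the following holds for every $q\ge q_0$ and every $V$. Let $u,u'\in\mathbb R^V$ be unit vectors, each with at most $CR$ nonzero entries. If $|\langle u',\mathcal F\Pi u\rangle|\ge\varepsilon$, then some split $W$ has $|W|=R$ and $|W\cap\operatorname{supp}u|\ge cR$.

It is essential that $c$ depends on neither $q$ nor $J$. We first record a standard fact about spaces of low-rank maps.

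**Lemma 5.** Let $\mathcal L$ be a linear space of maps $H\to H'$, all of rank at most $k$. There are subspaces $H_0\subseteq H$ of codimension at most $k^2$ and $H_0'\subseteq H'$ of dimension at most $k^2$ such that every $P\in\mathcal L$ maps $H_0$ into $H_0'$.

*Proof.* For as long as possible, choose $P_i\in\mathcal L$, a vector $x_i\in\bigcap_{a<i}\ker P_a$, and a functional $y_i$ vanishing on $\sum_{a<i}\operatorname{im}P_a$, with $y_i(P_ix_i)=1$. Suppose $j$ steps are made.

The matrix $(y_a(P_ix_b))_{a,b\le j}$ vanishes when $a>i$ or $b>i$, and its $(i,i)$ entry is $1$. We can therefore choose coefficients $c_j,\dots,c_1$, in this order, so that all trailing principal minors of the matrix of $\sum_ic_iP_i$ are nonzero. Hence $j\le k$. When the process stops, take $H_0=\bigcap_i\ker P_i$ and $H_0'=\sum_i\operatorname{im}P_i$. ∎

*Proof of Lemma 4.* Constants in $\gtrsim$, $\asymp$ and $O(\cdot)$ depend only on $C$ and $\varepsilon$.

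**Step 1: an invariant set.** Let $\delta=\varepsilon^2/4$. Let $T$ be the union of the $\Gamma$-orbits in which $\operatorname{supp}u$ has density at least $\delta$. Then $|T|\le CR/\delta$. On any other orbit $O$, Cauchy–Schwarz gives $\|\mathbf 1_O\Pi u\|^2\le\delta\|\mathbf 1_Ou\|^2$. So $f=\mathbf 1_T\Pi u$ satisfies $\|f\|\le1$ and $|\langle u',\mathcal Ff\rangle|\ge\varepsilon/2$.

**Step 2: an additive subgroup.** Put $\Lambda=4\sqrt C/\varepsilon$. Obtain $f_1$ from $f$ by deleting the entries larger than $\Lambda/\sqrt R$ in absolute value. There are at most $R/\Lambda^2$ of them. The submatrix of $\mathcal F$ between these entries and $\operatorname{supp}u'$ has Frobenius norm at most $\sqrt C/\Lambda=\varepsilon/4$. Hence $|\langle u',\mathcal Ff_1\rangle|\ge\varepsilon/4$.

By Cauchy–Schwarz and orthogonality of characters,
$$\frac{(\varepsilon/4)^4}{CR}\le\sum_\xi\mathcal Ff_1(\xi)^4=\frac1{R^2}\sum_{x_1+\dots+x_4=0}\ \prod_{i=1}^4f_1(x_i)\le\frac{\Lambda^4E(T)}{R^4}.$$
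Thus $E(T)\gtrsim R^3$ and $|T|\asymp R$. Fact B gives an $\mathbb F_2$-subspace $H$ with $|H|\asymp R$ and $|T\cap H|\gtrsim R$.

**Step 3: an $\mathbb F$-subspace.** For $\zeta\in\mathbb F$, let $r(\zeta)$ be the $\mathbb F_2$-rank of the map $H\to V/H$, $h\mapsto\zeta h+H$. Its kernel has size $|H\cap\zeta H|$ when $\zeta\ne0$. Considering kernels gives
$$r(\zeta+\omega)\le r(\zeta)+r(\omega),\qquad r(\zeta\omega)\le r(\zeta)+r(\omega),\qquad r(\zeta^{-1})=r(\zeta).$$

All the sets $\zeta(T\cap H)$ with $\zeta\neq0$ lie in $T$. By Cauchy–Schwarz,
$$\mathbb E_{\zeta\in\mathbb F^\times}|H\cap\zeta H|\ge|T\cap H|^2/|T|\gtrsim R .$$
So $r=O(1)$ on a set $\Omega\subseteq\mathbb F$ of size $\gtrsim q$. For large $q$ we have $|\Omega|^2>q$. Then, for every $\zeta\in\mathbb F$, the map $(\omega,\omega')\mapsto\omega+\zeta\omega'$ is not injective on $\Omega^2$. Therefore $\zeta=(\omega_1+\omega_2)/(\omega_3+\omega_4)$ with all $\omega_i\in\Omega$, and so $r(\zeta)=O(1)$ for every $\zeta$.

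Lemma 5 now gives $\mathbb F_2$-subspaces $H_0\subseteq H\subseteq H_1$, with both indices $O(1)$, such that $\zeta H_0\subseteq H_1$ for all $\zeta$. Let $W$ be the $\mathbb F$-span of $H_0$. Then $H_0\subseteq W\subseteq H_1$, so $|W|\asymp R$. Since $|W|/R$ is an integer power of $q$, we have $|W|=R$ for large $q$.

Some coset $a+W$ contains $\gtrsim R$ points of $T$, because $O(1)$ cosets cover $H$. If $a\notin W$, the same holds for the $q-1$ distinct cosets $\zeta a+W$. This is impossible for large $q$. Hence $|T\cap W|\gtrsim R$.

**Step 4: splitting.** Fix $i$, and let $g_\zeta\in\Gamma$ scale only $E_i$, by $\zeta$. Each $g_\zeta W$ contains $\gtrsim R$ points of $T$, and two distinct ones share at most $R/q$ points. For large $q$, inclusion–exclusion and $|T|=O(R)$ show that only $O(1)$ of them are distinct.

Thus $g_\zeta W=W$ for some $\zeta\ne1$. For $w\in W$, its component in $E_i$ equals $(g_\zeta w-w)/(\zeta-1)$ and so lies in $W$. As $i$ was arbitrary, $W$ is split. Finally, $T\cap W$ is a union of orbits, so $|W\cap\operatorname{supp}u|\ge\delta|T\cap W|\gtrsim R$. ∎

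## 4. A robust encoding of linear size

The next lemma uses the standard arithmetization of probabilistically checkable proofs. Its point is that the total length does not grow with the constants $B$ and $K$.

**Lemma 6.** Fix $q,\Delta,B$ and $K=2^e$ with $e\ge1$. Given a 3-CNF $\Phi$ with $\nu$ variables, each in at most $\Delta$ clauses, a randomized polynomial-time procedure produces the following with probability $1-o(1)$ as $\nu\to\infty$:

- integers $N,m$ with $NBm\le2\cdot10^4\Delta\nu$;
- a linear code $\mathcal C_0\subseteq\mathbb F^m$ of minimum distance at least $K$, and a nonzero linear code $\mathcal C\subseteq\mathcal C_0^N$;
- efficiently checkable constraints on *words* $w=(w_1,\dots,w_B)\in\mathcal C^B$.

Write $w_l(\tau)\in\mathcal C_0$ for the *symbol* of $w_l$ in *block* $\tau\in[N]$. Each constraint involves one symbol, or two symbols in different blocks. Call a word *valid* if it satisfies all constraints. Then:

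1. Valid words correspond bijectively to satisfying assignments of $\Phi$, and the assignment is efficiently computable from the word.
2. Every other word violates $K$ constraints whose sets of blocks are pairwise disjoint.

*Proof.* **Polynomials.** Put $\rho=e^2$, $g=2\rho+e$ and $N=2^g$. Identify blocks with points of $\{0,1\}^g$, and let $I$ be the set of points of weight at most $\rho$.

We use two elementary properties of multilinear polynomials. Arbitrary values on $I$ have a unique interpolant of degree at most $\rho$. A nonzero function of degree at most $d$ is nonzero at $2^{g-d}$ or more points.

Each of the $e-1$ weights strictly between $\rho$ and $g-\rho$ has binomial probability at most $g^{-1/2}$. So $|I|\ge\frac12(1-2^{-1/2})N\ge N/7$.

**Quadratic equations.** Impose $z\cdot z=z$ for each variable $z$. For each clause, let $a_1,a_2,a_3$ be the affine indicators that its literals are false. Introduce a new variable $z'$ and impose $a_1a_2=z'$ and $z'a_3=0$. The solutions over $\mathbb F$ correspond bijectively to satisfying assignments. Call an incidence between a variable and an equation a *wire*. There are at most $6\Delta\nu$ wires.

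Assign each variable and each equation independently to a uniformly random element of $\mathcal P=I\times[B]$. Put $\ell=\lceil12\Delta\nu/|\mathcal P|^2\rceil$. For each $(c,c')\in\mathcal P^2$, the number of wires from variables at $c$ to equations at $c'$ has mean at most $\ell/2$ and variance $O(\nu)$. By Chebyshev's inequality, with probability $1-o(1)$ all these numbers are at most $\ell$. Give the wires of each pair distinct slots in $[\ell]$.

Give each $c\in\mathcal P$ an unknown vector $x_c\in\mathbb F^k$, where $k=2|\mathcal P|\ell$. It consists of pieces $x_c[\mathrm{out},c']$ and $x_c[\mathrm{in},c']$ in $\mathbb F^\ell$, for $c'\in\mathcal P$. Require
$$x_c[\mathrm{out},c']=x_{c'}[\mathrm{in},c]\qquad\text{for all }c,c'. \tag{3}$$
At each $c$, also require that unused outgoing slots are zero, that outgoing slots of the same variable agree, and that the equations assigned to $c$ hold on the incoming slots. These are at most $k$ equations, and they can be written as
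$$Q_c^1(x_c)\circ Q_c^2(x_c)=Q_c^3(x_c). \tag{4}$$
Here the maps $Q_c^a:\mathbb F^k\to\mathbb F^k$ are affine and $\circ$ is the entrywise product. Solutions of (3) and (4) correspond bijectively to satisfying assignments.

**The codes.** Consider tuples $(x,y^1,y^2,y^3,h^0,h^1,h^2,h^3)$ of functions $\{0,1\}^g\to\mathbb F^k$. We require $x$ and the $y^a$ to have degree at most $\rho$, and the $h^a$ to have degree at most $2\rho$ and vanish on $I$. These tuples form a linear space.

The value of a tuple at a block lies in $\mathbb F^{8k}$. Cut this value into pieces of length $|I|$, and replace each piece by the $N$ values of its interpolant of degree at most $\rho$. This is an injective linear map onto a code $\mathcal C_0$ of length $m=16NB\ell$ and distance at least $2^{g-\rho}\ge K$. Let $\mathcal C$ consist of the tuples encoded in this way. For large $\nu$,
$$NBm=16N^2B^2\ell\le784|\mathcal P|^2\ell\le2\cdot10^4\Delta\nu .$$

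**The constraints.** Write $x_l,y_l^a,h_l^a$ for the functions encoded by $w_l$. Let $\chi_i$, $i\in I$, be the Lagrange basis of degree at most $\rho$, and put $Q^a_{\tau,l}=\sum_i\chi_i(\tau)Q^a_{(i,l)}$.

The constraint on a single symbol $w_l(\tau)$ is
$$Q^a_{\tau,l}(x_l(\tau))-y_l^a(\tau)=h_l^a(\tau)\quad(a=1,2,3),\qquad y_l^1(\tau)\circ y_l^2(\tau)-y_l^3(\tau)=h_l^0(\tau). \tag{5}$$
For $\tau\ne\tau'$, the constraint on $w_l(\tau)$ and $w_{l'}(\tau')$ is
$$\sum_{i'\in I}\chi_{i'}(\tau')\,x_l(\tau)[\mathrm{out},(i',l')]=\sum_{i\in I}\chi_i(\tau)\,x_{l'}(\tau')[\mathrm{in},(i,l)]. \tag{6}$$

Both sides of (5) have degree at most $2\rho$ in $\tau$. If (5) fails in one block, it therefore fails in at least $2^{g-2\rho}=K$ blocks.

The difference of the two sides of (6), defined for all $(\tau,\tau')$, has degree at most $\rho$ in each argument. Suppose it is not identically zero. Viewed as an array, it has at least $2^{g-\rho}\ge2K$ nonzero rows, each with at least $2K$ nonzero entries. Choosing greedily gives $K$ disjoint pairs $\tau\ne\tau'$ at which (6) fails. This proves property 2.

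For a valid word, (5) and (6) thus hold identically. Restricting to $I$ gives (3) and (4) for $x_{(i,l)}=x_l(i)$. Conversely, a solution of (3) and (4) extends uniquely to a valid word: interpolate $x_c$ and $Q^a_c(x_c)$, and define the $h_l^a$ by (5). Equation (6) holds on $I\times I$, hence everywhere. This proves property 1. ∎

## 5. Hiding a subspace

**Lemma 7.** Fix $q,\Delta$ and an integer $b\ge2$. From $\Phi$ as in Lemma 6 one can construct, with probability $1-o(1)$, a space $V=\bigoplus_iE_i$ and a set $\mathcal T\subseteq V$ with an efficient membership test, such that:

1. The dimension $M$ of $V$ is even and $M\le C_0\Delta\nu/b$, where $C_0$ is an absolute constant.
2. The split subspaces $W$ with $|W|=R$ and $|W\cap\mathcal T|>2R/q$ correspond bijectively to satisfying assignments.
3. Each such $W$ lies in $\mathcal T$, and its assignment is efficiently computable from a basis of $W$.

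*Proof.* Apply Lemma 6 with $B=\binom b2$ and $K=q^{2b+1}$. Index $[B]$ by pairs $i<i'$ in $[b]$, and call the elements of $[N]\times[m]$ *positions*.

A word $w$ assigns to each position $j$ a symmetric $b\times b$ matrix $Z_j$ with zero diagonal. Its $(i,i')$ entry is the $j$th coordinate of $w_{(i,i')}$. A typical point of the hidden subspace will reveal only a few products $Z_jz$. These have $b$ entries each, while $Z_j$ has about $b^2/2$. This is the source of the saving by a factor of order $b$.

**The summands.** We use three kinds.

- For each position $j$, there are three *base* summands $\mathbb F^b\times\mathbb F^b$, with elements written $(z,\varphi)$.
- For each block $\tau$, there is a *local view*. Its elements are $(z,(\varphi_j)_j)$ with $z,\varphi_j\in\mathbb F^b$, where $j$ ranges over the positions of $\tau$. We require $(\varphi_j(i))_j\in\mathcal C_0$ for each $i\in[b]$.
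- There is one *global view*, defined in the same way using all positions and the code $\mathcal C$.

Their total dimension $M_0$ is at most $10Nmb$. Put $D=(3Nm+N+1)b$. Every summand has dimension at least $2b$, so $M_0\ge2D$. Add a padding summand of dimension $M_0-2D$. Then $M=2(M_0-D)\le20Nmb$, which gives property 1.

For a word $w$, define a split subspace $W(w)$ as follows. In each base summand at $j$, take the graph $\{(z,Z_jz)\}$. In each view, take the graph $\{(z,(Z_jz)_j)\}$. Take the whole padding summand. The dimension of $W(w)$ is $M/2$, and $W(w)$ determines $w$.

**The tests.** On $\mathbb F^b\times\mathbb F^b$ use the nondegenerate form
$$[(z,\varphi),(z',\varphi')]=z\cdot\varphi'+z'\cdot\varphi .$$
Let $\mathcal T$ be the set of points of $V$ that pass all of the following tests.

- **(T1)** Every base component satisfies $z\cdot\varphi=0$.
- **(T2)** For every base component $(z,\varphi)$ at $j$ and every view component $(z',(\varphi'_{j'})_{j'})$ that covers $j$, we have $[(z,\varphi),(z',\varphi_j')]=0$.
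- **(T3)** In every base component, $z=0$ implies $\varphi=0$.
- **(T4)** If the local view at $\tau$ has $z$ equal to the $i'$th basis vector, say that it *displays* $(\varphi_j(i))_j$ as the symbol $w_{(i,i')}(\tau)$, for each $i<i'$. Every constraint of Lemma 6 whose symbols are all displayed must be satisfied by them.

In characteristic $2$, a symmetric matrix with zero diagonal satisfies $z\cdot Z_jz=0$ and $z\cdot Z_jz'+z'\cdot Z_jz=0$. Hence $W(w)\subseteq\mathcal T$ for every valid $w$.

**Soundness.** Let $W$ be split of dimension $M/2$. Suppose that a uniformly random point of $W$ passes the tests with probability greater than $2/q$. The components of this point are independent. Outside the padding, $W$ has dimension at least $D$. Let $U_{j,1},U_{j,2},U_{j,3}$ be its components in the base summands at $j$.

A nonzero polynomial of degree at most $2$ vanishes with probability at most $2/q$. So (T1) and (T2) hold identically on $W$. Polarizing (T1) gives $U_{j,a}\subseteq U_{j,a}^\perp$ for the form $[\cdot,\cdot]$, and hence $\dim U_{j,a}\le b$. Put
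$$d_j=\min_a\,(b-\dim U_{j,a})\ge0 .$$

Call $j$ *bad* if some $U_{j,a}$ contains a vector $(0,\varphi)\ne0$, and *good* otherwise. Each bad position fails (T3) with probability at least $q^{-b}$, independently of the others. Since $(1-q^{-b})^K\le e^{-q}<2/q$, fewer than $K$ positions are bad.

Let $W'$ be the component of $W$ in a view, and let $W''\subseteq W'$ consist of its elements with $z=0$. At a good position $j$, some $U_{j,a}$ has $z$-projection of dimension $b-d_j$. By (T2), the coordinate $\varphi_j$ on $W''$ is then confined to a space of dimension $d_j$. An element of $W''$ that vanishes at all good positions is zero, because both codes have distance at least $K$. Therefore
$$\dim W''\le\sum_{j\text{ in the view}}d_j,\qquad \dim W'\le b+\dim W''.$$

Each position has three base summands and lies in two views. Summing dimensions gives
$$D\le D-3\sum_jd_j+2\sum_jd_j .$$
So all $d_j$ vanish and all $W''$ are zero. Every component outside the padding then has dimension at most $b$. Since the total is at least $D$, each has dimension exactly $b$.

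The global view is now the graph of a linear map $z\mapsto(Z_jz)_j$. By (T2), the graph of $Z_j$ lies in $U_{j,a}^\perp=U_{j,a}$, so it equals $U_{j,a}$. By (T1), $Z_j$ is symmetric with zero diagonal. By (T2) again, the local views are graphs of the same matrices. By the definition of the global view, each sequence $(Z_j(i,i'))_j$ lies in $\mathcal C$. Counting dimensions shows that $W$ contains the whole padding summand. Hence $W=W(w)$ for a word $w$.

If $w$ were invalid, it would violate $K$ constraints on disjoint sets of blocks. Each would be displayed with probability at least $q^{-2b}$, independently. Then (T4) would pass with probability at most $(1-q^{-2b})^K\le e^{-q}<2/q$. So $w$ is valid. ∎

## 6. The hard designs

### 6.1 A near isometry with one hidden relation

Take $V$ and $\mathcal T$ from Lemma 7. Index columns by the disjoint union $\mathcal T\sqcup V$, and put $s=2R$. There are $p\le2R^2$ columns. For $v=(u,u')$, with $u$ extended by zero outside $\mathcal T$, define
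$$Gv=(u'-\mathcal F\Pi u,\ u-\Pi u).$$
This is a rational matrix, computable in time $(R\nu)^{O(1)}$. It satisfies
$$\|Gv\|^2=\|v\|^2-2\langle u',\mathcal F\Pi u\rangle. \tag{7}$$
In particular, its columns have norm $1$, and $\|Gv\|^2\le2\|v\|^2$ for all $v$.

If $\Phi$ is uniquely satisfiable, let $W^*$ be the corresponding subspace. Let $S_1=W^*\subseteq\mathcal T$, let $S_2=(W^*)^\perp\subseteq V$, and let $S=S_1\sqcup S_2$. Then $|S|=s$, and $G\mathbf 1_S=0$ by (2). For a vector $v$, let $a_1,a_2,a_0$ be the sums of its entries over $S_1$, $S_2$ and $S^c$. Put $a=a_1+a_2$.

**Proposition 8.** Let $q$ be sufficiently large in terms of $t$ and $\varepsilon$ only, and let $\|v\|_0\le ts$. If $\Phi$ is unsatisfiable, then $\big|\|Gv\|^2-\|v\|^2\big|\le\varepsilon\|v\|^2$. If $\Phi$ is uniquely satisfiable, then
$$\Big|\|Gv\|^2-\|v\|^2+\frac{4a_1a_2}s\Big|\le\varepsilon\|v\|^2. \tag{8}$$

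*Proof.* Apply Lemma 4 with parameters $2t$ and $\varepsilon/2$, and take $q\ge q_0$ with $2/q<c$. Write $u=u_0+u_1$, where $u_1$ is the restriction of $u$ to $W^*$. In the unsatisfiable case put $u_1=0$.

By Lemma 7, no split subspace of size $R$ contains $cR$ points of $\operatorname{supp}u_0$. Lemma 4 therefore gives
$$|\langle u',\mathcal F\Pi u_0\rangle|\le\tfrac\varepsilon2\|u'\|\|u_0\| .$$
With (7), this settles the unsatisfiable case.

The function $\Pi u_1$ is supported on $W^*$ and invariant under nonzero scalars. So $\mathcal F\Pi u_1$ is constant on cosets of $(W^*)^\perp$ and invariant under nonzero scalars. On $(W^*)^\perp$ it equals $a_1/R$. Each value it takes elsewhere is repeated at least $(q-1)R$ times, and so has absolute value at most $\|u_1\|/\sqrt{(q-1)R}$. Thus
$$\Big|\langle u',\mathcal F\Pi u_1\rangle-\frac{a_1a_2}R\Big|\le\sqrt{\frac{2t}{q-1}}\,\|u'\|\|u_1\|\le\tfrac\varepsilon2\|u'\|\|u_1\|$$
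for large $q$. Now use (7) and $2\|u\|\|u'\|\le\|v\|^2$. ∎

### 6.2 Weak recovery suffices

**Lemma 9.** Let $\Phi$ be uniquely satisfiable, $\eta\in(0,1]$ and $q\ge64/\eta^4$. From any $v\ne0$ with $\langle v,\mathbf 1_S\rangle\ge\eta\sqrt s\|v\|$, the satisfying assignment can be found in time $(R\nu)^{O(1)}$ with probability at least $1/2$.

*Proof.* Let $T=\{j:v_j\ge\eta\|v\|/(2\sqrt s)\}$. Then $|T|\le8R/\eta^2$. The entries of $v$ on $S\cap T$ sum to at least $\eta\sqrt s\|v\|/2$, so $|S\cap T|\ge\eta^2s/4$. Hence one of $S_1,S_2$ has at least $\eta^2R/4$ elements in $T$. Any proper subspace of it has at most $R/q\le\eta^2R/8$ elements.

Consequently, $M/2$ independent uniform draws from $T$ form a basis of that subspace with probability at least $(\eta^4/64)^{M/2}\ge1/R$. Repeat this $R$ times. A basis of $S_1$ or $S_2$ determines $W^*$, and hence the assignment, which can be verified. ∎

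The constants are chosen in the following order. First $q$ is fixed in terms of $t,\varepsilon,\eta$. Suppose that an algorithm running in time polynomial in $p$ finds a vector as in Lemma 9 with constant probability. By repeating it and accepting only verified assignments, we solve the problem of Fact A in time
$$q^{C'\Delta\nu/b}\,\nu^{O(1)},$$
where $C'$ does not depend on $b$. Taking $b$ large contradicts Fact A.

Inequality (1) with $\beta=\mathbf 1_S$ gives $2\langle\hat\beta,\beta\rangle\ge\|\hat\beta\|^2+\eta^2s\ge2\eta\sqrt s\|\hat\beta\|$ and $\hat\beta\neq0$. To prove a class hard, it therefore suffices to build a design in that class for which $A\mathbf 1_S$ is known.

### 6.3 Proofs of Theorems 1(a) and 2

The hypotheses on $\lambda$ and $\kappa$ are strict inequalities. We may thus increase $t$ slightly and ignore the rounding of $ts$.

For $\theta>0$ define
$$A_\theta=\begin{pmatrix}G\\ \sqrt{\theta/s}\;\mathbf 1^\top\end{pmatrix},\qquad y=A_\theta\mathbf 1_S=\begin{pmatrix}0\\ \sqrt{\theta s}\end{pmatrix}.$$
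The response $y$ does not depend on $S$. Changing $\theta$ by $o(1)$ makes all entries rational and does not affect the conclusions below.

Let $\|v\|_0\le ts$, and suppose $v$ has $\alpha s$ nonzero entries in $S$, where $0\le\alpha\le1$. Terms with denominator $\alpha$ are read as zero when $\alpha=0$. By Cauchy–Schwarz,
$$\frac{(|a_1|+|a_2|)^2}{\alpha s}+\frac{a_0^2}{(t-\alpha)s}\le\|v\|^2. \tag{9}$$

**Lower eigenvalue.** Since $4a_1a_2\le a^2$, inequality (8) gives
$$\|A_\theta v\|^2\ge(1-\varepsilon)\|v\|^2+\frac{\theta(a+a_0)^2-a^2}s .$$
Regard the last term as a quadratic form in the vector $\big(a/\sqrt{\alpha s},\,a_0/\sqrt{(t-\alpha)s}\big)$, whose norm is at most $\|v\|$ by (9). The form has trace $\theta t-\alpha$ and determinant $-\theta\alpha(t-\alpha)\le0$.

Let $\mu\in(0,1)$ be the smaller root of
$$\mu^2-(1+\theta t)\mu+\theta=0 .$$
The characteristic polynomial of the form, evaluated at $-(1-\mu)$, equals
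$$(1-\mu)^2+(\theta t-\alpha)(1-\mu)-\theta\alpha(t-\alpha).$$
This vanishes at $\alpha=1$. It is decreasing for $\alpha\in[0,1]$, because $t\ge2$, and so it is nonnegative there. Hence the smaller eigenvalue of the form is at least $-(1-\mu)$, and
$$\lambda_{ts}(A_\theta)\ge\mu-\varepsilon. \tag{10}$$

As $\theta\to\infty$, we have $\mu\to1/t$. Given $\lambda<1/t$, fix $\theta$ and $\varepsilon$ with $\mu-\varepsilon>\lambda$. The columns have squared norm $1+\theta/s=1+o(1)$, so rescaling by $1-o(1)$ gives a normalized design with $\lambda_{ts}\ge\lambda$. This proves Theorem 1(a).

**Upper eigenvalue.** Take $\theta=1/t$, so that $\mu=1-\sqrt{1-1/t}$. By Cauchy–Schwarz, and because $\alpha\le1$,
$$\frac{(a+a_0)^2}{ts}\le\frac{a^2}{\alpha s}+\frac{a_0^2}{(t-\alpha)s},\qquad \frac{a^2}{\alpha s}-\frac{4a_1a_2}s\le\frac{(|a_1|+|a_2|)^2}{\alpha s}.$$
Together with (8) and (9), these give $L_{ts}(A_{1/t})\le2+\varepsilon$. By (10),
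$$\kappa_{ts}(A_{1/t})\le\frac{2+\varepsilon}{1-\sqrt{1-1/t}-\varepsilon}\ \xrightarrow[\varepsilon\to0]{}\ 2t+2\sqrt{t(t-1)}=\kappa^*(t)+1 .$$
Rescaling turns these bounds, with ratio $\kappa$, into $\delta_{ts}\le(\kappa-1)/(\kappa+1)$. For $t=2$ the limit is $(3+2\sqrt2)/(5+2\sqrt2)=(7+4\sqrt2)/17$. This proves Theorem 2. ∎

### 6.4 Proof of Theorem 3

For (a), use $G$ itself, with $t$ increased to an integer. If $\Phi$ is unsatisfiable, then $\delta_{ts}(G)\le\varepsilon$ by Proposition 8. If $\Phi$ is uniquely satisfiable, then $G\mathbf 1_S=0$. A distinguisher would contradict Fact A for large $b$.

For (b), take a perfect square $t\ge3C+2$, and let $\varepsilon=1/4$. Let $A$ be $A_{1/t}$ with the rows of $(4t)^{-1/2}I_p$ appended, and append zeros to $y$. Then $A$ has full column rank, and for every integer $r$,
$$\kappa_r(A)\le\frac{2+r/(ts)+1/(4t)}{1/(4t)}=8t+1+\frac{4r}s .$$
The promised sparsity bound therefore implies $16\|v\|_0/s\le20C+8t+5$, so $\|v\|_0\le ts$. Comparison with $\mathbf 1_S$ gives $\|Av-y\|^2\le s/(4t)+1$.

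Put $x=(a+a_0)/s$, so that $\|v\|^2\ge x^2s/t$. If $a^2\le s\|v\|^2/4$, then (8) gives
$$\|Av-y\|^2\ge\frac{\|v\|^2}2+\frac st(1-x)^2\ge\frac st\Big(\frac{x^2}2+(1-x)^2\Big)\ge\frac s{3t}.$$
This is impossible for large $s$. So $v$ or $-v$ satisfies the hypothesis of Lemma 9 with $\eta=1/2$, which contradicts Fact A. ∎

## 7. The matching algorithm

We prove Theorem 1(b) using the multi-stage Lasso of Zhang [20]. Since $\lambda>1/t$, we can fix $\eta\in(0,1)$ such that
$$\omega:=\frac{(1+\eta)^3}{t-1-\eta}\qquad\text{satisfies}\qquad \gamma:=\lambda-(1-\lambda)\omega>0 .$$

Let $y=Y/\sqrt n$ and $S=\operatorname{supp}\beta$, and let $\beta^\circ$ be the least squares estimator on $S$. The vector $g=A^\top(y-A\beta^\circ)$ vanishes on $S$. The coordinates of $g$ off $S$, and those of $\beta^\circ-\beta$ on $S$, are sub-Gaussian with variance proxy at most $\sigma^2/(\lambda n)$. So, with probability at least $1-2/p$,
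$$\|g\|_\infty\le\tau,\qquad\|\beta^\circ-\beta\|_\infty\le\tau,\qquad\text{where }\tau=2\sigma\sqrt{\log p/(\lambda n)} .$$
We work on this event. Put $\Lambda=(1+1/\eta)\tau$. For $T\subseteq[p]$, let $\hat\beta(T)$ minimize
$$\tfrac12\|y-Av\|^2+\Lambda\|v_{T^c}\|_1 .$$

**Claim.** If $|T\setminus S|\le\eta s$, then $\|\hat\beta(T)-\beta^\circ\|^2\le C_1\Lambda^2|S\triangle T|$, where $C_1=4(1+\omega)^2/\gamma^2$.

*Proof.* Put $h=\hat\beta(T)-\beta^\circ$, $U=S\cup T$ and $u=h_{U^c}$. Comparing the objective with its value at $\beta^\circ$ gives
$$\tfrac12\|Ah\|^2+(\Lambda-\tau)\|u\|_1\le\Lambda\|h_{S\triangle T}\|_1\le\Lambda\sqrt{|S\triangle T|}\,\|h_U\|. \tag{11}$$
Let $k=\lceil ts\rceil-|U|\ge(t-1-\eta)s$. Since $|S\triangle T|\le(1+\eta)s$, inequality (11) implies
$$\|u\|_1^2/k\le\omega\|h_U\|^2. \tag{12}$$

We now use Maurey's argument. Draw an index $j$ with probability $|u_j|/\|u\|_1$, and form the vector $\|u\|_1\operatorname{sign}(u_j)e_j$. Let $z$ be the average of $k$ independent such vectors, or $z=0$ if $u=0$. Then $\mathbb Ez=u$, and $h_U+z$ is $\lceil ts\rceil$-sparse. Since the columns of $A$ have norm at most $1$,
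$$\|Ah\|^2+\frac{\|u\|_1^2}k\ge\mathbb E\|A(h_U+z)\|^2\ge\lambda\,\mathbb E\|h_U+z\|^2=\lambda\Big(\|h\|^2+\frac{\|u\|_1^2-\|u\|^2}k\Big).$$
Using (12) twice, the second time together with $\|u\|\le\|u\|_1$, we obtain
$$\|Ah\|^2\ge\gamma\|h_U\|^2+\lambda(1-1/k)\|u\|^2\ge\frac\gamma{1+\omega}\|h\|^2 .$$
Substituting this in (11) proves the claim. ∎

Put $\vartheta=\Lambda\sqrt{2C_1/\eta}$. Start from $T=\emptyset$, and repeatedly replace $T$ by $\{j:|\hat\beta(T)_j|>\vartheta\}$. After $\lceil\log_2p\rceil+1$ updates, output $\hat\beta(T)$.

By the claim, at most $\frac\eta2|S\triangle T|\le\eta s$ coordinates of $\hat\beta(T)-\beta^\circ$ have absolute value at least $\vartheta$. So the condition $|T\setminus S|\le\eta s$ is preserved. Every iterate thus has squared error $O(\tau^2s)$, which is the first assertion.

If all nonzero $|\beta_j|$ exceed $2\vartheta+\tau$, then every element of the new set $S\triangle T$ is one of those large coordinates. Hence $|S\triangle T|$ at least halves with each update. At the end $T=S$, and the claim gives $\hat\beta(T)=\beta^\circ$. ∎

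## 8. Scope and open questions

The lower bounds exclude every polynomial running time. They do not give NP-hardness or an exponential lower bound. The boundary case $\lambda=1/t$ is not decided here, nor is the exact two-sided threshold within $[\kappa^*(t),\kappa^*(t)+1]$. The results concern estimation of $\beta$ and sparse fitting. The sample complexity of efficient prediction with dense output, for arbitrary designs [2,10], is a separate question that they do not settle.

## References

1. K. Axiotis, M. Sviridenko. Sparse convex optimization via adaptively regularized hard thresholding. *JMLR*, 2021.
2. R.-D. Buhai, J. Ding, S. Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. COLT 2024; arXiv:2402.14103.
3. T. T. Cai, A. Zhang. Sparse representation of a polytope and recovery of sparse signals and low-rank matrices. *IEEE Trans. Inform. Theory*, 2014; arXiv:1306.1154.
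4. C. Calabro, R. Impagliazzo, V. Kabanets, R. Paturi. The complexity of Unique $k$-SAT: an isolation lemma for $k$-CNFs. *JCSS*, 2008.
5. M. Davies, R. Gribonval. Restricted isometry constants where $\ell^p$ sparse recovery can fail for $0<p\le1$. *IEEE Trans. Inform. Theory*, 2009.
6. D. Donoho, P. Stark. Uncertainty principles and signal recovery. *SIAM J. Appl. Math.*, 1989.
7. W. T. Gowers. A new proof of Szemerédi's theorem for arithmetic progressions of length four. *GAFA*, 1998.
8. A. Gupte, N. Vafa, V. Vaikuntanathan. Sparse linear regression and lattice problems. arXiv:2402.14645.
9. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *JCSS*, 2001.
10. J. Kelner, F. Koehler, R. Meka, D. Rohatgi. Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409.
11. G. Lecué, S. Mendelson. Sparse recovery under weak moment assumptions. arXiv:1401.2188.
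12. H. Lin, V. Mirrokni, D. P. Woodruff. The condition-number barrier in sparse least squares. arXiv:2608.02588.
13. B. K. Natarajan. Sparse approximate solutions to linear systems. *SIAM J. Comput.*, 1995.
14. A. Natarajan, Y. Wu. Computational complexity of certifying restricted isometry property. APPROX 2014.
15. M. Ndaoud. Scaled minimax optimality in high-dimensional linear regression: a non-convex algorithmic regularization approach. arXiv preprint, 2020.
16. R. I. Oliveira. The lower tail of random quadratic forms, with applications to ordinary least squares and restricted eigenvalue properties. arXiv:1312.2903.
17. G. Raskutti, M. Wainwright, B. Yu. Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls. *IEEE Trans. Inform. Theory*, 2011.
18. I. Ruzsa. An analog of Freiman's theorem in groups. *Astérisque* 258, 1999.
19. T. Tao, V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.
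20. T. Zhang. Multi-stage convex relaxation for feature selection. *Bernoulli*, 2013.
21. Y. Zhang, M. Wainwright, M. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. COLT 2014.
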